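\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\wt}{\widetilde}
\newcommand{\bb}{\mathbf b}
\newcommand{\dd}{\mathbf d}
\newcommand{\vv}{\mathbf v}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\med}{median}
\DeclareMathOperator{\tr}{tr}

\title{Dynamic Streaming Spectral Sparsification\\ within a $\log\log n$ Factor of Optimal Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

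\begin{document}
\maketitle

\begin{abstract}
We study how many bits are needed to compute a spectral sparsifier of an $n$-vertex graph in one pass over edge insertions and deletions. We give a linear sketch of $O(\e^{-2}n\log^3 n\log\log n)$ bits, random seeds included, from which a reweighted subgraph that is a $(1\pm\e)$-spectral sparsifier can be recovered with high probability in $\e^{-2}n^{1+o(1)}$ time. For constant $\e$ this is within an $O(\log\log n)$ factor of the $\Omega(n\log^3n)$ bits needed just to output a spanning forest [Nelson--Yu'19]. With $O(\e^{-2}n\log^4n/\log\log n)$ bits, recovery takes $\wt O(\e^{-2}n)$ time. Earlier sketches lose further powers of $\log n$, and the gap to the lower bound was left open in [Kapralov--Nouri--Sidford--Tardos'19].

The main saving comes from coloring the vertices at random, which lets many sampling rates share the same counters. We also show that constantly many sketches can serve an entire chain of coarse sparsifiers, and that columns of regularized inverse Laplacians can replace ball carving at only a constant factor loss.
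\end{abstract}

\section{Introduction}

A linear sketch of a graph is a short list of linear measurements of its edge indicator vector. It can be kept up to date while edges are inserted and deleted, and since the work of Ahn, Guha and McGregor~\cite{AGM12a} such sketches have been the standard tool for dynamic graph streams. For spanning forest the space complexity is known exactly: $O(n\log^3n)$ bits suffice~\cite{AGM12a}, and Nelson and Yu~\cite{NY19} proved that every algorithm with constant success probability needs $\Omega(n\log^3 n)$ bits.

A subgraph that is a spectral sparsifier contains a spanning forest, so the same lower bound applies to finding one. Kapralov, Lee, Musco, Musco and Sidford~\cite{KLMMS17} gave a sketch of size $\e^{-2}n\log^{O(1)}n$ for this problem. Kapralov, Nouri, Sidford and Tardos~\cite{KNST19} (see also~\cite{KMM20}) obtained such a bound together with nearly linear recovery time. The latter paper observes that locality sensitive hashing would save some logarithms in space at the price of an $n^{o(1)}$ factor in time, notes that this would still not reach $n\log^3 n$, and leaves the matter for future work.

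The extra logarithms are built into the framework of~\cite{KLMMS17,KNST19}. Each vertex stores an $\ell_2$ heavy hitters sketch for each of $\Theta(\log n)$ sampling rates and each of $\Theta(\log n)$ steps in a chain of coarse sparsifiers. Each of these sketches must handle $\e^{-2}\log n$ heavy coordinates, at $\Theta(\log^2n)$ bits apiece. This amounts to $\e^{-2}n\log^5n$ bits even with brute force recovery and free randomness. The ball carving step of~\cite{KNST19} raises the number of heavy coordinates to $\e^{-2}\log^7n$, so its parameters, which were not optimized, give $\e^{-2}n\log^{11}n$ bits before the seed of the pseudorandom generator is counted.

\paragraph{Our result.} We remove the cost of the chain, of ball carving and of the generator, and we reduce the cost of the sampling rates from $\log n$ to $\log\log n$.

\begin{theorem}[Spectral Sparsification in Nearly Optimal Space]\label{thm:main}
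Let $\e\in(0,1)$ and $2\le T\le n$. There is a single pass algorithm for streams of edge insertions and deletions to a simple unweighted $n$-vertex graph $G$ that maintains a linear sketch in
\[
O\left(\e^{-2}\,n\log^3n\cdot\Big(\log\log n+\frac{\log n}{\log T}\Big)\right)
\]
bits, including all random seeds, and spends $\wt O(\e^{-2})$ time per update. With high probability it recovers from the sketch, in $\wt O(\e^{-2}nT)$ time, a weighted subgraph $H$ of $G$ with $O(\e^{-2}n\log n)$ edges such that $(1-\e)L_G\preceq L_H\preceq(1+\e)L_G$.
\end{theorem}

The table shows the two most useful choices of $T$. Its first two rows are the counts made above; those papers state their bounds with an unspecified power of $\log n$.
\begin{center}
\begin{tabular}{lll}
\hline
 & space in bits & recovery time\\ \hline
\cite{KLMMS17}, seeds not counted & $\e^{-2}n\log^5n$ & $\Omega(n^2)$\\
\cite{KNST19}, seeds not counted & $\e^{-2}n\log^{11}n$ & $\wt O(\e^{-2}n)$\\
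Theorem~\ref{thm:main}, $T=\log n$ & $\e^{-2}n\log^4n/\log\log n$ & $\wt O(\e^{-2}n)$\\
Theorem~\ref{thm:main}, $T=n^{1/\log\log n}$ & $\e^{-2}n\log^3n\log\log n$ & $\e^{-2}n^{1+o(1)}$\\
lower bound~\cite{NY19} & $n\log^3n$ & \\ \hline
\end{tabular}
\end{center}
Thus, for constant $\e$, a spectral sparsifier costs at most $O(\log\log n)$ times as much space as a spanning forest. We do not know whether this last factor is necessary, or whether the smallest space bound can be combined with $\wt O(\e^{-2}n)$ time, and we do not claim that the logarithmic factors are optimal when $\e=o(1)$. Space refers to the memory kept during the stream, which is what the lower bound constrains. Fast recovery uses a further $\wt O(n)$ bits of scratch memory. Polynomial time recovery fits within the stated bound (Section~\ref{sec:proof}).

\paragraph{Precision sampling, vertex sampling, and heavy hitters.} Several of our ingredients are borrowed. The plan of reading sampled edges off sketched electrical flows, along the chain of~\cite{LMP13}, is from~\cite{KLMMS17}, and the goal of using only $\wt O(n)$ flows is from~\cite{KNST19}. Superimposing sampling rates by scaling up rarely sampled coordinates is precision sampling~\cite{AKO11}; the $\ell_p$ samplers of~\cite{JST11} already save a logarithm for $p<2$ over $p=2$. That vertex sampling makes an edge stand out against a thick path was used for spanners in~\cite{FKN21} and for weighted sparsification in~\cite{CKL22}. Our counters are a variant of CountSketch~\cite{CCF04}, decoded with the codes of~\cite{LNNT16} in the manner of~\cite{BNS18}. Sampling by resistance with bounded independence appears in~\cite{DMVZ20}. Our contribution is the way these are combined, together with Lemma~\ref{lem:sample}, Claims~\ref{cl:test}--\ref{cl:mass}, and the reuse of sketches in Theorem~\ref{thm:correct}.

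\paragraph{Prior work.} Cut sparsifiers in dynamic streams were obtained in~\cite{AGM12b,GKP12}. Spectral sparsifiers with polynomially larger space were obtained in~\cite{AGM13,KMMMN19}. Space bounds that are tight up to doubly logarithmic factors are known for $k$-edge connectivity certificates in dynamic streams~\cite{SY25} and for spectral sparsifiers in insertion-only streams~\cite{CWXZ25}.

Other recent work allows arbitrary updates to edge weights. In that model cut sparsifiers take $\wt O(\e^{-2}n)$ space~\cite{CKL22,LMW26} and approximate minimum cut takes $\wt O(n/\e)$ space~\cite{LNSW26}, while constant accuracy spectral sparsification has sketching dimension $\wt\Theta(n^{6/5})$~\cite{CKL22,CCY26}. In particular, Theorem~\ref{thm:main} cannot extend to that model. To our knowledge, the bounds of~\cite{KLMMS17,KNST19,KMM20} for unweighted spectral sparsification had not been improved.

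\section{Preliminaries}

\noindent\textbf{General Notation.} Let $G=(V,E)$ with $V=[n]$, and let $\chi_u$ be the $u$-th standard basis vector. For a pair $e=\{u,v\}$ with $u<v$, put $\bb_e=\chi_u-\chi_v$. The Laplacian of $G$ is $L=\sum_{e\in E}\bb_e\bb_e^\top$. Its nonzero eigenvalues lie in $[n^{-2},n]$.

Logarithms are binary, $\Lambda=\lceil\log n\rceil$, and $\wt O$ hides powers of $\Lambda$. ``With high probability'' (w.h.p.) means with probability $1-n^{-C}$ for any desired constant $C$, on which the other constants may depend. We take union bounds over polynomially many such events without comment. We assume that $n$ is large and that $\e\ge n^{-1/2}$; for smaller $\e$ one can store and output $G$ itself.

Each vertex $u$ has a \emph{left port} $u^+$ and a \emph{right port} $u^-$. The ports of the pair $e=\{u,v\}$, $u<v$, are $e^+=u^+$ and $e^-=v^-$. Thus $E$ is a simple bipartite graph on the $2n$ ports.

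\medskip\noindent\textbf{Effective Resistance.} For a positive definite $M$, let $R^M_e=\bb_e^\top M^{-1}\bb_e$. Our coarse sparsifiers have the following form.

\begin{definition}\label{def:adm}
A matrix $M$ is \emph{admissible} if $L\preceq M\preceq 4nI$ and $M=L_H+\gamma I$, where $H$ is a weighted graph with $O(n\Lambda)$ edges, and $\gamma$ and all edge weights are at least $n^{-3}$. Its \emph{scales} are the numbers $\mu\in\{\gamma,2\gamma,4\gamma,\dots\}$ with $\mu\le 8n$, and we write $M_\mu=L_H+\mu I$. Its \emph{test vectors} are the vectors $x=M_\mu^{-1}\dd$, where $\mu$ is a scale and $\dd$ is some $\chi_u$ or some $\bb_e$. The \emph{value} of such a test vector is $\dd^\top x$.
\end{definition}

\noindent\textbf{Spectral Approximation.} We write $A\preceq B$ if $B-A$ is positive semidefinite, and $\|\cdot\|$ for the Euclidean and operator norms. The three external results that we use are stated in Appendix~\ref{app}: matrix Bernstein (Fact~\ref{fact:bern}), Laplacian solvers (Fact~\ref{fact:solve}), and list recovery (Fact~\ref{fact:code}).

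\section{Main result}

Section~\ref{sec:overview} explains the ideas informally and is not used in the proofs. Section~\ref{sec:alg} states the algorithm and proves it correct. Section~\ref{sec:maint} bounds the size of the sketch, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:main}.

\subsection{Overview of the approach}\label{sec:overview}

Take $\e$ constant. An edge $e$ of resistance $1/D$ should be sampled at the rate $2^{-s}\approx\Lambda/D$, which we call level $s$. There is a potential $x$ that drops by $1$ across $e$ and has energy $x^\top Lx=D$. The edges sampled at level $s$ carry energy about $\Lambda$, so a CountSketch with $O(\Lambda)$ buckets and $O(\Lambda)$ rows detects $e$. This takes $O(\Lambda^3)$ bits per vertex, which is nearly our whole budget. Hence many levels must share their counters.

Suppose that we put all levels in one sketch, and multiply an edge that survives exactly to level $s+j$ by $2^{j/p}$, relative to level $s$. Two examples pull the exponent $p$ in opposite directions.

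\begin{example}[Star]
Let $x$ drop by $1$ across $D$ edges at one vertex. For $j<0$, level $s+j$ contributes noise of energy $\Lambda2^{-j}\cdot2^{2j/p}$. If $p=2$, every denser level contributes $\Lambda$, and the logarithm we hoped to save comes back. If $p=4/3$, the total is $O(\Lambda)$.
\end{example}

\begin{example}[Thick Path]
Let $x$ drop by $1/\ell$ across each of $\ell$ consecutive layers of $D\ell$ edges, where $\ell$ is a power of $n$. If $p=4/3$, level $s+j$ contributes energy $\Lambda2^{j/2}$. Now the sparser levels drown out $e$.
\end{example}

\paragraph{Sampling by coloring:} We use $p=4/3$ and suppress the thick path. Give each port one of $k$ random colors, and keep only monochromatic edges. This performs a factor $k$ of the sampling that we had to do anyway. When we look for $e$, however, we can ignore all colors but its own, and an edge disjoint from $e$ lands in that color with probability only $1/k^2$. The spare factor $k$ lets a block of $\log k$ levels share counters. At level $s$ we can afford $\log k=\Omega(s)$, so the blocks grow geometrically and $O(\log\log n)$ of them cover all levels.

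Two things have to be proved. Edges that touch $e$ do not enjoy the spare factor; Claim~\ref{cl:star} shows that the edges at any one vertex behave like the star. Also, one coloring disconnects the graph; Lemma~\ref{lem:sample} shows that the average of $O(\e^{-2})$ colored samples is nevertheless a sparsifier. Applying matrix Chernoff to whole samples would require $\e^{-2}\log n$ of them.

\paragraph{Test vectors without ball carving:} We cannot try a separate potential for every pair. Instead we connect all vertices to ground with conductance $\mu$ and inject a unit of current at a single vertex. For a suitable power-of-two scale $\mu$, one endpoint of $e$ has resistance $\Theta(R_e)$ to ground, and half of its potential is lost across $e$ (Claim~\ref{cl:test}). So $O(n\Lambda)$ potentials expose every edge, with only a constant factor loss.

\paragraph{Reusing sketches along the chain:} Decoding needs a coarse sparsifier that is independent of the sketch. We keep two groups of sketches, and each is decoded with the coarse sparsifier of the other. Decoding is exact, so each group's sparsifier depends only on its own randomness, and the two stay independent throughout the chain. A group still chooses its sampling levels from its own earlier output. We neutralize that dependence by averaging over twenty consecutive levels.

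\subsection{Our algorithm and proof of correctness}\label{sec:alg}

The algorithm maintains independent copies of a \emph{basic sketch}, which does not depend on $\e$. All random choices below are uniform and mutually independent unless stated otherwise.

\paragraph{Levels and blocks.} Partition the levels $0,1,2,\dots$ into consecutive blocks, stopping once level $\Lambda$ is covered. The block that starts at level $a$ consists of the levels $a,\dots,a+\kappa$ and has $k=2^\kappa$ colors, where
\[
\kappa=\min\big\{\lfloor\log T\rfloor,\ \max\{0,\lfloor a/4-\log\Lambda\rfloor\}\big\}.
\]
Thus $k\le\min\{T,2^a\}$, and
\begin{equation}\label{eq:k}
k>1\quad\Longrightarrow\quad (k\Lambda)^4\le 2^a .
\end{equation}

A basic sketch draws $2\Lambda$-wise independent numbers $U_e\in\{j/4^\Lambda:1\le j\le4^\Lambda\}$, one for each pair. For each block it draws a color $c(p)\in[k]$ for every port $p$. A pair $e$ is \emph{present} at a level $s$ of the block if
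\[
c(e^+)=c(e^-)\qquad\text{and}\qquad U_e\le k2^{-s}.
\]
This has probability exactly $2^{-s}$. Let $\xi_{e,s}$ be $2^s$ if $e$ is present at level $s$ and $0$ otherwise. Then $\xi_{e,0}=1$, and we also put $\xi_{e,s}=1$ for $s<0$.

The \emph{height} $h_e$ of $e$ in the block is the largest $j\in\{0,\dots,\kappa\}$ with $U_e\le k2^{-a-j}$, and its \emph{coefficient} is $z_e=\lceil2^{3h_e/4}\rceil$. If there is no such $j$, then $z_e=0$. Neither depends on the colors.

\paragraph{The counters of a block.} Let $q=\Theta(\Lambda)$ and $m=\Theta(\Lambda/\log\Lambda)$, with sufficiently large constants. The block has $m$ \emph{chunks}. In chunk $t$, each port $p$ gets a random \emph{name} $\nu_t(p)\in[\Lambda^5]$. Fact~\ref{fact:code} turns the names into a code $\Enc$ that maps ports to $\Sigma^m$, where $|\Sigma|=\Lambda^{O(1)}$. Each symbol of $\Sigma$ carries a name, and the name of $\Enc(p)_t$ is $\nu_t(p)$.

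Each chunk has $r$ \emph{rows}, where $r=O(\log\Lambda)$ is odd and $r\ge8\ln(\Lambda|\Sigma|)$. A row has random maps $g^+,g^-:\Sigma\to[q]$ and pairwise independent signs $\sigma_e\in\{\pm1\}$. In a row of chunk $t$, a pair $e$ with $c(e^+)=c(e^-)$ belongs to the \emph{cell}
\[
\big(c(e^+),\ g^+(\Enc(e^+)_t),\ g^-(\Enc(e^-)_t)\big)\in[k]\times[q]\times[q].
\]
Other pairs belong to no cell. For each cell of each row we maintain the vector
\[
y=\sum_{e\in E\text{ in the cell}}\sigma_ez_e\bb_e\in\mathbb Z^n .
\]
Most of its coordinates are identically zero and are not stored (Section~\ref{sec:maint}).

For $x\in\R^n$, a left port $p$ and a symbol $\omega$, let $\score_t(x,p,\omega)$ be the median of $|x^\top y|$ over the rows of chunk $t$, where $y$ is the vector of the cell $(c(p),g^+(\Enc(p)_t),g^-(\omega))$. For a right port $p$, use the cell $(c(p),g^+(\omega),g^-(\Enc(p)_t))$ instead.

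\paragraph{Sparsification along the chain.} We keep three groups of independent basic sketches. Groups $1$ and $2$ each have a large constant number of them, and group $3$ has $\Theta(\e^{-2})$. Let $\xi^i_{e,s}$ be the average of $\xi_{e,s}$ over group $i$; it can be computed from the seeds. Put $\gamma_\ell=n2^{-\ell}$ and $K_\ell=L+\gamma_\ell I$ for $0\le\ell\le d:=3\Lambda$.

To \emph{choose levels from} $M$ means to build the estimates $\wt R_e$ of Fact~\ref{fact:solve} for $M$, with fresh coins, and to define
\[
s_e=\left\lfloor\log\frac1{8\Lambda\wt R_e}\right\rfloor .
\]
These numbers are evaluated on demand. Let $C_0=2^{26}$.

\begin{algorithm}[H]
\caption{\textsc{Sparsify}}\label{alg:sp}
\begin{algorithmic}[1]
\State $M^1_0\gets2nI$, \ $M^2_0\gets2nI$
\For{$\ell=1,\dots,d$ and $i=1,2$}
 \State $F\gets$ union of \textsc{RecoverEdges}$(\Pi,M^{3-i}_{\ell-1})$ over the sketches $\Pi$ of group $i$
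 \State choose levels $s_e$ from $M^i_{\ell-1}$, and let $w_e=\frac1{20}\sum_{j=0}^{19}\xi^i_{e,s_e-j}$
 \State $M^i_\ell\gets\frac32\big(\gamma_\ell I+\sum_{e\in F}w_e\bb_e\bb_e^\top\big)$
\EndFor
\State $F\gets$ union of \textsc{RecoverEdges}$(\Pi,M^1_d)$ over the sketches $\Pi$ of group $3$
\State choose levels $s_e$ from $M^1_d$, and let $w_e=\xi^3_{e,s_e}$
\State \Return the edges $e\in F$ with $w_e>0$, with weights $w_e$
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{\textsc{RecoverEdges}$(\Pi,M)$}\label{alg:rec}
\begin{algorithmic}[1]
\State $F\gets\emptyset$; build estimates $\wt R_e$ for $M$ with fresh coins
\For{each block of $\Pi$ (with first level $a$), scale $\mu$, vertex $u$ and port $p$ of $u$}
 \For{each chunk $t$}
  \State $\mathcal L_t\gets$ for each name, one symbol $\omega$ of that name maximizing $\score_t(M_\mu^{-1}\chi_u,p,\omega)$
 \EndFor
 \For{each $p'\in\Dec(\mathcal L_1,\dots,\mathcal L_m)$ such that $p,p'$ are the two ports of a pair $e$}
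  \If{$e$ is present at level $a$ and $2^{a+h_e}\wt R_e\ge1/(2C_0\Lambda)$}\label{ln:vis}
   \If{$\med_t\score_t(M^{-1}\bb_e,p,\Enc(p')_t)\ge z_e\wt R_e/2$} add $e$ to $F$\label{ln:ver}
   \EndIf
  \EndIf
 \EndFor
\EndFor
\State \Return $F$
\end{algorithmic}
\end{algorithm}

Correctness rests on two lemmas. The first says that the relevant sampled edges are all found. The second says that the sample is a sparsifier.

\begin{lemma}[Edge Recovery]\label{lem:rec}
Let $M$ be a fixed admissible matrix and $\Pi$ a basic sketch. With high probability, \textsc{RecoverEdges}$(\Pi,M)$ returns a subset of $E$ that contains every $e\in E$ that is present at some level $s\ge0$ with $2^sR^M_e\ge1/(C_0\Lambda)$.
\end{lemma}

\begin{lemma}[Colored Sampling]\label{lem:sample}
Fix a positive definite $K$ with $L\preceq K\preceq2nI$, and fix integers $s(e)$, $e\in E$, with $2^{s(e)}R^K_e\le1/\Lambda$. Let $\bar\xi_{e,s}$ be the average of $\xi_{e,s}$ over $\rho\le n^2$ independent basic sketches. With high probability,
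\[
\Big\|K^{-1/2}\Big(\sum_{e\in E}\bar\xi_{e,s(e)}\bb_e\bb_e^\top-L\Big)K^{-1/2}\Big\|=O(\rho^{-1/2}).
\]
\end{lemma}

In Lemma~\ref{lem:sample} we have $R^K_e\ge1/n$, so $s(e)\le\Lambda$ and the sum is well defined.

We prove Lemma~\ref{lem:rec} through four claims, in which $M$ is a fixed admissible matrix. The first two are deterministic.

\begin{claim}[Single Source Test Vectors]\label{cl:test}
For every pair $e$ there are a scale $\mu$ and an ordering $(u,v)$ of its endpoints such that $x=M_\mu^{-1}\chi_u$ satisfies $x_u\ge R^M_e/4$ and $x_v\le x_u/2$.
\end{claim}
\begin{proof}
We use two standard properties of a positive definite, diagonally dominant matrix with nonpositive off-diagonal entries: its inverse is entrywise nonnegative, and its principal submatrices and Schur complements are of the same kind.

Let $R=R^M_e\ge1/(2n)$, and let $\Gamma(\mu)$ be the larger of the two diagonal entries of $M_\mu^{-1}$ at the endpoints of $e$. Since $M^{-1}$ is entrywise nonnegative, $\Gamma(\gamma)\ge R/2$. Also $\Gamma(\mu)\le1/\mu$, and $\Gamma(2\mu)\ge\Gamma(\mu)/2$ because $M_{2\mu}\preceq2M_\mu$. Hence the first $\mu\in\{\gamma,2\gamma,\dots\}$ with $\Gamma(\mu)\le R/2$ has $\Gamma(\mu)\ge R/4$ and $\mu\le\max\{\gamma,4/R\}\le8n$. Let $u$ be an endpoint attaining $\Gamma(\mu)$. Then $x_u=\Gamma(\mu)\ge R/4$.

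Let $S_\mu$ be the Schur complement of $M_\mu$ onto $\{u,v\}$, and let $-\beta(\mu)$ be its off-diagonal entry. With $O=V\setminus\{u,v\}$ and $N_\mu=(M_\mu)_{OO}$,
\[
\beta(\mu)=-M_{uv}+M_{uO}N_\mu^{-1}M_{Ov}\ge0.
\]
The matrix $N_\gamma^{-1}-N_\mu^{-1}=(\mu-\gamma)N_\gamma^{-1}N_\mu^{-1}$ is entrywise nonnegative, so $\beta(\mu)\le\beta(\gamma)$. Diagonal dominance gives $S_\gamma\succeq\beta(\gamma)\bb_e\bb_e^\top$, with $\bb_e$ restricted to $\{u,v\}$. As $R=\bb_e^\top S_\gamma^{-1}\bb_e$, it follows that $\beta(\gamma)\le1/R$.

Finally, $S_\mu(x_u,x_v)^\top=(1,0)^\top$, so $(S_\mu)_{vv}x_v=\beta(\mu)x_u$. Since $1/(S_\mu)_{vv}\le(S_\mu^{-1})_{vv}\le\Gamma(\mu)\le R/2$, we get $x_v\le x_u/2$.
\end{proof}

In a unit electrical flow in $G$, at most one unit passes through any vertex. A test vector is a potential in a different graph, and we know only that $L\preceq M$. Part (c) below shows that a weak form of the bound survives. The proof uses the classical device of truncating a potential.

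\begin{claim}[Potential Drops at a Vertex]\label{cl:star}
Let $x$ be a test vector of value $R$, and let $\delta_f=|\bb_f^\top x|/R$. Then
\[
\text{(a) }\sum_{f\in E}\delta_f^2\le\frac1R,\qquad
\text{(b) }\delta_f\le1\text{ for all }f,\qquad
\text{(c) }\sum_{f\in E:\,w\in f}\delta_f^{4/3}\le\frac8R\text{ for all }w\in V.
\]
\end{claim}
\begin{proof}
Write $x=M_\mu^{-1}\dd$. Part (a) is the inequality $x^\top Lx\le x^\top M_\mu x=R$.

If $\dd=\chi_u$, put $x_o=0$. If $\dd=\chi_u-\chi_v$, put $x_o=x_v$. In both cases $R=x_u-x_o>0$. For a closed interval $J$, let $\pi_J:\R\to J$ be the nearest point map and let $\phi=\pi_J-\pi_J(0)$. This function is nondecreasing and $1$-Lipschitz, so $(\phi(\zeta)-\phi(\zeta'))^2\le(\phi(\zeta)-\phi(\zeta'))(\zeta-\zeta')$ for all $\zeta,\zeta'$. Apply this to each edge of $H$, and with $\zeta'=0$ to each diagonal term of $\mu I$. With $\phi$ acting entrywise, we get
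\begin{equation}\label{eq:clamp}
\phi(x)^\top L\phi(x)\le\phi(x)^\top M_\mu\phi(x)\le\phi(x)^\top M_\mu x=\pi_J(x_u)-\pi_J(x_o).
\end{equation}
For $J=[x_u,\infty)$ and for $J=(-\infty,x_o]$ the right side vanishes. Then $\phi(x)=0$, so $\pi_J(x_w)=\pi_J(x_u)$ for every $w$. Hence all entries of $x$ lie in $[x_o,x_u]$, which proves (b).

For (c), take $J=[x_w,x_w+\delta R]$ with $\delta>0$. The right side of~\eqref{eq:clamp} is at most $\delta R$, and each neighbor $w'$ of $w$ with $x_{w'}\ge x_w+\delta R$ contributes $(\delta R)^2$ to the left side. So there are at most $1/(\delta R)$ such neighbors. The same holds for neighbors below $x_w$. Thus at most $2/(\delta R)$ edges at $w$ have $\delta_f\ge\delta$, and the sum in (c) is at most $\int_0^1\frac43\delta^{1/3}\cdot\frac2{\delta R}\,d\delta=8/R$.
\end{proof}

Now fix a block, a test vector $x$ of value $R$, and $j\in\{0,\dots,\kappa\}$ with
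\begin{equation}\label{eq:vis}
2^{a+j}R\ge\frac1{4C_0\Lambda}.
\end{equation}
Let $\tau=2^{3j/4}R$. For $f\in E$ define $\mass(f)=\min\{1,(z_f\bb_f^\top x)^2/\tau^2\}$. The mass of a set of edges is the sum of their masses.

\begin{claim}[Noise in a Color Class]\label{cl:mass}
With high probability over the numbers $U_f$ and the colors, the following hold for every color $i$.
\begin{enumerate}
\item[(i)] For every port, the edges at that port whose other port has color $i$ have mass $O(\Lambda)$.
\item[(ii)] The edges with both ports of color $i$ have mass $O(\Lambda^2)$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $s=a+j$. An edge $f$ has height $j+l$ with probability at most $k2^{-s-l}$, and in that case its mass is at most $4\min\{1,2^{3l/2}\delta_f^2\}$. Therefore
\[
\E\mass(f)\le4k2^{-s}\sum_{l=-\infty}^{\kappa}\min\{2^{-l},2^{l/2}\delta_f^2\}
=O(k2^{-s})\cdot\min\{\delta_f^{4/3},\sqrt k\,\delta_f^2\}.
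\]
For the first bound in the minimum, split the sum into two geometric series at $2^{-l}=\delta_f^{4/3}$. For the second, use $l\le\kappa$.

By~\eqref{eq:vis}, $2^{-s}/R=O(\Lambda)$. So Claim~\ref{cl:star} bounds the expected mass at any port by $O(k\Lambda)$, and the expected mass of $E$ by $O(k^{3/2}\Lambda)$. The masses lie in $[0,1]$ and are $2\Lambda$-wise independent, so by Fact~\ref{fact:bern} the same bounds hold w.h.p. Fix such numbers $U_f$.

The quantity in (i) is now a sum of independent terms in $[0,1]$ with mean $O(\Lambda)$. This proves (i).

For (ii), reveal the colors of the right ports first. The mass of the edges whose right port has color $i$ is a sum of independent terms, one per right port. Each term is $O(k\Lambda)$ and the mean is $O(\sqrt k\Lambda)$, so the sum is $O(k\Lambda^2)$ w.h.p. Fix right colors for which this holds and (i) holds at all left ports. The quantity in (ii) is then a sum of independent terms, one per left port. Each term is $O(\Lambda)$ and the mean is $O(\Lambda^2)$, so the sum is $O(\Lambda^2)$ w.h.p.
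\end{proof}

A pair $e$, which need not be an edge, is \emph{visible} to $x$ in the block if it is present at level $a$ and~\eqref{eq:vis} holds with $j=h_e$. Below, $\alpha<1/2$ is the constant of Fact~\ref{fact:code}.

\begin{claim}[Accuracy of Scores]\label{cl:score}
With high probability the following holds for every block, every test vector $x$ of value $R$, every pair $e$ visible to $x$, and both orderings $(p,p')$ of its ports. For all but $\alpha m$ chunks $t$, every symbol $\omega$ with name $\nu_t(p')$ satisfies
\begin{equation}\label{eq:score}
\Big|\score_t(x,p,\omega)-\mathbf 1[e\in E,\ \omega=\Enc(p')_t]\cdot z_e|\bb_e^\top x|\Big|\le z_eR/10 .
\end{equation}
\end{claim}
\begin{proof}
Fix the numbers $U_f$ and the colors so that Claim~\ref{cl:mass} holds for all blocks and all $x,j$ satisfying~\eqref{eq:vis}. Fix a block, $x$ and $e$, and measure mass with $j=h_e$, so that $\tau\le z_eR$. By symmetry let $p=e^+$. Let $\mathcal C$ be the set of edges other than $e$ whose ports both have color $c(p)$. It has mass $O(\Lambda^2)$, and its edges at $p$ or $p'$ have mass $O(\Lambda)$.

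Call $f\in\mathcal C$ \emph{confusable} in chunk $t$ if $f^+\ne p$ and $\nu_t(f^+)=\nu_t(p)$, or if $f^-\ne p'$ and $\nu_t(f^-)=\nu_t(p')$. The confusable edges have expected mass $O(\Lambda^{-3})$. Call the chunk \emph{clean} if their mass is at most $1/\Lambda$. By Markov's inequality, each chunk fails to be clean with probability at most $1/\Lambda$, and these events are independent. So the probability that more than $\alpha m/2$ chunks are not clean is at most
\begin{equation}\label{eq:chunks}
2^m\Lambda^{-\alpha m/2},
\end{equation}
which is below any desired inverse polynomial by the choice of $m$. Fix all names, and with them the code.

Consider a clean chunk $t$, a symbol $\omega$ with name $\nu_t(p')$, and the cell that $\score_t(x,p,\omega)$ reads in one row. Let $f\in\mathcal C$ be not confusable. If $f^+\ne p$, then $\Enc(f^+)_t\ne\Enc(p)_t$, and $g^+$ agrees on these two symbols with probability $1/q$. If $f^-\ne p'$, then $\Enc(f^-)_t\ne\omega$, and $g^-$ independently agrees on these with probability $1/q$. So $f$ lies in the cell with probability $1/q$ if it shares a port with $e$, and with probability $1/q^2$ otherwise. The mass $\mathfrak m$ of the edges of $\mathcal C$ in the cell therefore satisfies
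\[
\E\,\mathfrak m\le1/\Lambda+O(\Lambda/q+\Lambda^2/q^2)\le1/500,
\]
provided the constant in $q=\Theta(\Lambda)$ is large enough.

Let $N$ be the contribution of these edges to $x^\top y$. Given $g^\pm$ with $\mathfrak m<1$, none of their masses is truncated, so $\E_\sigma N^2=\mathfrak m\tau^2$ and $\Pr_\sigma[|N|>\tau/10]\le100\,\mathfrak m$. The last inequality is trivial when $\mathfrak m\ge1$. Hence $|N|\le\tau/10$ with probability at least $4/5$. The pair $e$ itself lies in the cell if $\omega=\Enc(p')_t$, and otherwise does so with probability $1/q$. So, with probability at least $3/4$, the reading $|x^\top y|$ of this row obeys the bound in~\eqref{eq:score}.

The rows are independent, so their median violates~\eqref{eq:score} with probability at most $\exp(-r/8)\le1/(\Lambda|\Sigma|)$. By a union bound over $\omega$, each clean chunk fails with probability at most $1/\Lambda$, independently of the others. The probability that more than $\alpha m/2$ clean chunks fail is again at most~\eqref{eq:chunks}.
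\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rec}]
Assume that Claim~\ref{cl:score} holds and that each $\wt R_e$ is within a factor $1.1$ of $R^M_e$.

A pair $e$ that passes line~\ref{ln:vis} is visible to $x=M^{-1}\bb_e$, whose value is $\bb_e^\top x=R^M_e$. By Claim~\ref{cl:score}, the median in line~\ref{ln:ver} is at least $0.9z_eR^M_e$ if $e\in E$, and at most $0.1z_eR^M_e$ otherwise. The threshold lies between $0.45z_eR^M_e$ and $0.55z_eR^M_e$. So such a pair is accepted exactly when it is an edge, and $F\subseteq E$.

Now let $e\in E$ be present at a level $s$ with $2^sR^M_e\ge1/(C_0\Lambda)$. In the block of $s$ we have $a+h_e\ge s$, so $e$ passes line~\ref{ln:vis} if it gets there. Take $\mu$, $u$ and $x=M_\mu^{-1}\chi_u$ from Claim~\ref{cl:test}. The value $R=x_u$ is at least $R^M_e/4$, so $e$ is visible to $x$. Moreover $|\bb_e^\top x|\ge R/2$. Let $p$ be the port of $e$ at $u$, and let $p'$ be its other port. In all but $\alpha m$ chunks, the symbol $\Enc(p')_t$ scores at least $0.4z_eR$, while every other symbol of the same name scores at most $0.1z_eR$. In these chunks $\Enc(p')_t\in\mathcal L_t$. By Fact~\ref{fact:code}, $\Dec$ outputs $p'$, and $e$ is added to $F$.

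Every test vector has value at least $1/(12n)$. Hence all these comparisons have the same outcome if the scores are computed with additive error $2n^{-2}$.
\end{proof}

We turn to the sample itself. The difficulty is that a single vertex can carry a constant fraction of the energy in some direction, so its color has a large effect. We split the incidence matrix into a part that is small at every right port and a part that is small at every left port.

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Edges with $s(e)\le0$ contribute no error, and we discard them. Let $\vv_e=K^{-1/2}\bb_e$. Then $\sum_e\vv_e\vv_e^\top\preceq I$ and $2^{s(e)}\|\vv_e\|^2\le1/\Lambda$. Assign $e$ to the block of $s(e)$, and let $k_e$ be the number of colors of that block. Let $\eta^{(j)}_e$ be $k_e$ if $e$ is monochromatic in that block of the $j$-th sketch, and $0$ otherwise. Let $\bar\eta_e$ be the average over $j$. The main task is to show that w.h.p.
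\begin{equation}\label{eq:color}
\Big\|\sum_e(\bar\eta_e-1)\vv_e\vv_e^\top\Big\|=O(\rho^{-1/2}).
\end{equation}

\emph{Splitting the matrix.} Only edges with $k_e>1$ contribute to~\eqref{eq:color}. Let $A$ have the rows $\vv_e^\top$ for these edges, so $\|A\|\le1$. Let $W^{(j)}$ be diagonal with entries $\eta^{(j)}_e-1$, and let $W$ be the average of the $W^{(j)}$. We must bound $\|A^\top WA\|$.

A \emph{star} is the set of these edges that have a given block and a given port. It is a left or right star according to the port. Distinct stars have independent colors at their ports. A subscript $S$ denotes restriction to the rows in $S$, and for $W$ and $W^{(j)}$ also to the columns in $S$. For a star $S$ in a block with $k_S$ colors, put $\theta_S=(k_S\Lambda)^{-2}$. By~\eqref{eq:k}, $\|\vv_e\|^2\le\theta_S^2$ for $e\in S$.

For a right star $S$, let $Q_S$ be the orthogonal projection of $\R^S$ onto the span of the eigenvectors of $A_SA_S^\top$ with eigenvalue above $\theta_S$. Since $Q_S\preceq A_SA_S^\top/\theta_S$,
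\begin{equation}\label{eq:diag}
(Q_S)_{ee}\le\theta_S\qquad(e\in S).
\end{equation}
Let $Q$ be the direct sum of the $Q_S$, and write $A=X+Y$ with $X=(I-Q)A$ and $Y=QA$. Both have norm at most $1$. By construction, $\|X_S\|^2\le\theta_S$ for every right star $S$.

We also have $\|Y_S\|^2\le\theta_S$ for every left star $S$. Indeed, $YY^\top\preceq Q$. The edges of $S$ lie in distinct right stars, so the principal submatrix of $Q$ on $S$ is diagonal, and~\eqref{eq:diag} bounds its entries.

\emph{The terms $X^\top WX$ and $Y^\top WY$.} Fix all left colors. Then $X^\top WX$ is the sum of the matrices $\rho^{-1}X_S^\top W^{(j)}_SX_S$ over sketches $j$ and right stars $S$. These are independent and have mean zero. Each has norm at most $k_S\theta_S/\rho\le1/(\rho\Lambda^2)$, and the sum of their squares is at most
\[
\sum_{j,S}\rho^{-2}k_S^2\theta_S\,X_S^\top X_S\preceq\frac{I}{\rho\Lambda^2}.
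\]
Fact~\ref{fact:bern} gives $\|X^\top WX\|=O(\rho^{-1/2})$ w.h.p. Exchanging left and right gives the same bound for $Y^\top WY$.

\emph{The cross term.} Since $Y^\top=A^\top Q$, we have
\begin{equation}\label{eq:cross}
\|Y^\top WX\|^2\le\|QWX\|^2=\Big\|\sum_{S\text{ right}}X_S^\top W_SQ_SW_SX_S\Big\|.
\end{equation}
Fix a right star $S$ and a sketch $j$. Let $P_i$ be the coordinate projection onto the edges of $S$ whose left port has color $i$. The matrix $Q_SP_iQ_S$ has mean $Q_S/k_S$. It is a sum of independent positive semidefinite terms, one per edge, each of norm at most $\theta_S$ by~\eqref{eq:diag}. So w.h.p.
\[
\|P_iQ_SP_i\|=\|Q_SP_iQ_S\|=O(1/k_S+\theta_S\Lambda)=O(1/k_S).
\]
Fix left colors for which this holds for all $S,j,i$. Now $W^{(j)}_S=k_SP_i-I$ for a uniformly random $i$. It has mean zero, and
\[
\E\big[W^{(j)}_SQ_SW^{(j)}_S\big]=k_S\sum_iP_iQ_SP_i-Q_S\preceq O(1)\cdot I,
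\]
because the $P_i$ have disjoint supports. The sketches are independent, so $\E[W_SQ_SW_S]\preceq O(1/\rho)\cdot I$. Hence the sum in~\eqref{eq:cross} has expectation at most $O(1/\rho)\cdot X^\top X\preceq O(1/\rho)\cdot I$.

By Hoeffding's inequality there is a constant $C$ such that w.h.p. $\|W_S\|^2\le Ck_S^2\Lambda/\rho$ for all $S$. Replace by zero each term of~\eqref{eq:cross} for which this fails. With high probability this changes nothing. The new terms are independent and positive semidefinite, their expectations are no larger than before, and each has norm at most $Ck_S^2\Lambda\theta_S/\rho=C/(\rho\Lambda)$. By Fact~\ref{fact:bern}, their sum has norm $O(1/\rho)$ w.h.p. This proves~\eqref{eq:color}.

\emph{Sampling within the colors.} Fix colors that satisfy~\eqref{eq:color}, and include the edges with $k_e=1$ again. The remaining error is the sum of the matrices $\rho^{-1}\big(\xi^{(j)}_{e,s(e)}-\eta^{(j)}_e\big)\vv_e\vv_e^\top$ over all $j$ and $e$. These are $2\Lambda$-wise independent, have mean zero, and have norm at most $1/(\rho\Lambda)$. The conditional second moment of $\xi^{(j)}_{e,s(e)}$ is $2^{s(e)}\eta^{(j)}_e$, so their expected squares sum to at most
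\[
\frac1{\rho\Lambda}\sum_e\bar\eta_e\vv_e\vv_e^\top\preceq O\Big(\frac1{\rho\Lambda}\Big)\cdot I .
\]
By Fact~\ref{fact:bern}, this error is also $O(\rho^{-1/2})$ w.h.p.
\end{proof}

\begin{theorem}[Correctness of Algorithm~\ref{alg:sp}]\label{thm:correct}
With high probability, all the matrices $M^i_\ell$ are admissible, and \textsc{Sparsify} returns a weighted subgraph $H$ of $G$ with $O(\e^{-2}n\Lambda)$ edges and $(1-\e)L\preceq L_H\preceq(1+\e)L$.
\end{theorem}
\begin{proof}
Define the \emph{ideal run} to be Algorithm~\ref{alg:sp} with $F$ replaced by $E$ throughout, using the same seeds and the same coins for choosing levels. Denote its matrices by $\bar M^i_\ell$. The ideal run never calls \textsc{RecoverEdges}. Hence $\bar M^i_\ell$ is determined by $G$, the seeds of group $i$, and the coins used to choose the levels of group $i$. In particular, it is independent of the other two groups.

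\paragraph{The ideal chain.} We show by induction that w.h.p. each $\bar M^i_\ell$ is admissible and
\begin{equation}\label{eq:inv}
K_\ell\preceq\bar M^i_\ell\preceq2K_\ell .
\end{equation}
For $\ell=0$ this follows from $0\preceq L\preceq nI$. Let $\ell\ge1$. Put $K=K_\ell$, $R_e=R^K_e$ and $s^*_e=\lfloor\log(1/(\Lambda R_e))\rfloor$. These quantities are deterministic. So, if groups $1$ and $2$ are large enough, Lemma~\ref{lem:sample} shows that w.h.p.
\begin{equation}\label{eq:fixed}
0.9K\preceq\gamma_\ell I+\sum_{e\in E}\xi^i_{e,s^*_e-j}\bb_e\bb_e^\top\preceq1.1K\qquad(0\le j\le23).
\end{equation}
The inductive hypothesis gives $K\preceq\bar M^i_{\ell-1}\preceq4K$. Therefore $R_e/8\le\wt R_e\le2R_e$, and
\begin{equation}\label{eq:levels}
s^*_e-4\le s_e\le s^*_e .
\end{equation}
However the levels $s_e$ depend on the sample, it follows that
\[
\frac1{20}\sum_{j=4}^{19}\xi^i_{e,s^*_e-j}\ \le\ w_e\ \le\ \frac1{20}\sum_{j=0}^{23}\xi^i_{e,s^*_e-j}.
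\]
By~\eqref{eq:fixed}, the matrix $\gamma_\ell I+\sum_{e\in E} w_e\bb_e\bb_e^\top$ lies between $\frac{16}{20}\cdot0.9K=0.72K$ and $\frac{24}{20}\cdot1.1K=1.32K$. Multiplying by $3/2$ gives~\eqref{eq:inv}.

If $w_e>0$, then by~\eqref{eq:levels} the edge $e$ is present in some sketch of the group at a level $s\ge\max\{0,s^*_e-23\}$ that contributes to $w_e$. This level satisfies
\begin{equation}\label{eq:need}
2^sR_e\ge2^{-24}/\Lambda .
\end{equation}
If the group has $\rho$ sketches, then $w_e\ge2^s/(20\rho)$, and so $w_eR_e=\Omega(1/(\rho\Lambda))$. On the other hand, $\sum_ew_eR_e=\tr\big(K^{-1}\sum_ew_e\bb_e\bb_e^\top\big)\le2n$. So only $O(\rho n\Lambda)$ weights are positive. As $\rho$ is constant here, $\bar M^i_\ell$ is admissible.

\paragraph{The ideal output.} Let $K=K_d$. By~\eqref{eq:inv}, the levels chosen from $\bar M^1_d$ satisfy~\eqref{eq:levels} for this $K$. They are independent of group $3$. Lemma~\ref{lem:sample} with $\rho=\Theta(\e^{-2})$ therefore gives, w.h.p.,
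\[
-\tfrac\e2K\preceq L_H-L\preceq\tfrac\e2K .
\]
Since $H$ is a subgraph of $G$, the matrix $L_H-L$ vanishes on $\ker L$. On the orthogonal complement of $\ker L$ we have $K\preceq2L$, because $\gamma_d\le n^{-2}$. Hence $(1-\e)L\preceq L_H\preceq(1+\e)L$. Inequality~\eqref{eq:need} and the count that follows it apply again, and show that $H$ has $O(\e^{-2}n\Lambda)$ edges.

\paragraph{The actual run equals the ideal run.} Let $\Pi$ be a sketch of group $i\in\{1,2\}$. The matrix $\bar M^{3-i}_{\ell-1}$ is independent of $\Pi$, so we may condition on it and apply Lemma~\ref{lem:rec} whenever it is admissible. The same holds for $\bar M^1_d$ and each sketch of group $3$. By a union bound, w.h.p. \textsc{RecoverEdges} succeeds on all of these ideal inputs. No independence between different steps is needed.

Suppose the two runs agree before step $\ell$. Then step $\ell$ calls \textsc{RecoverEdges} on the ideal input $M=\bar M^{3-i}_{\ell-1}\preceq4K_\ell$, so $R^M_e\ge R_e/4$. By~\eqref{eq:need}, every edge with $w_e>0$ is present in some sketch of group $i$ at a level $s$ with $2^sR^M_e\ge1/(C_0\Lambda)$. Thus $F$ contains all these edges, and $F\subseteq E$. It follows that $M^i_\ell=\bar M^i_\ell$. The same argument applies to the final step.
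\end{proof}

\subsection{Maintenance of sketches}\label{sec:maint}

We first count the blocks. There are $O(\log\Lambda)$ blocks with $a<8\log\Lambda+8$. For larger $a$ we have $\kappa\ge\min\{\lfloor\log T\rfloor,a/8\}$, so passing to the next block either multiplies $a$ by at least $9/8$ or adds at least $\log T$ to it. The number of blocks is therefore
\begin{equation}\label{eq:blocks}
O(\log\Lambda+\Lambda/\log T).
\end{equation}

A block has $mr=O(\Lambda)$ rows. In a given row, the pairs at a port lie in $q$ cells, since the port determines two of the three coordinates of the cell. We call these the \emph{cells of the port}. Coordinate $u$ of a cell vector can be nonzero only in the cells of $u^+$ and $u^-$, so a row needs at most $2qn$ counters, whatever the value of $k$. Each counter is an integer of magnitude $O(nk)$. Thus the counters of a block take $O(n\Lambda^3)$ bits.

The colors and names of a block are stored explicitly, in $O(n(\log k+m\log\Lambda))=O(n\Lambda)$ bits. The code and the maps $g^\pm$ take $\Lambda^{O(1)}$ further bits. The numbers $U_e$ are the values of a random polynomial of degree less than $2\Lambda$ over the field with $4^\Lambda$ elements, and the signs of a row take $O(\Lambda)$ bits. So the seeds are smaller than the counters, and no pseudorandom generator is needed.

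An update to a pair $e$ changes at most two counters in each row. Their positions and increments are computed from the seeds in $\Lambda^{O(1)}$ time.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:correct} gives the accuracy and the number of edges. There are $O(\e^{-2})$ basic sketches. Each uses $O(n\Lambda^3)$ bits per block and $\wt O(1)$ time per update, so~\eqref{eq:blocks} gives the stated space and update time.

\paragraph{Recovery time.} Consider one call to \textsc{RecoverEdges}. For each block, scale $\mu$, row and cell, we compute $M_\mu^{-1}y$ to entrywise error $n^{-2}$ by Fact~\ref{fact:solve}. We keep coordinate $u$ of the result only if the cell is a cell of $u^+$ or $u^-$. A row has $kq^2=\wt O(T)$ cells, so this takes $\wt O(nT)$ time in total and $\wt O(n)$ memory. By symmetry of $M_\mu$,
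\[
(M_\mu^{-1}\chi_u)^\top y=(M_\mu^{-1}y)_u,\qquad (M^{-1}\bb_{\{u,v\}})^\top y=(M^{-1}y)_u-(M^{-1}y)_v\quad(u<v).
\]
Hence every score that the algorithm needs can be read off the stored coordinates, with an error that Lemma~\ref{lem:rec} tolerates. Since $|\Sigma|=\Lambda^{O(1)}$, forming the lists, decoding them and testing the candidates takes $\wt O(1)$ time per port. So the call takes $\wt O(nT)$ time and returns $\wt O(n)$ edges.

There are $O(\Lambda+\e^{-2})$ calls. The weights are accumulated one sketch at a time: by~\eqref{eq:need} and Lemma~\ref{lem:rec}, a sketch contributes only to the weights of edges that were recovered from it. The total time is $\wt O(\e^{-2}nT)$.
\end{proof}

Finally, we justify the remark on scratch memory made in the introduction. Process one block and one scale at a time, keeping also the coordinates for the scale $\gamma$. Test each candidate as soon as it is produced, and discard it unless it contributes to a weight. Then everything apart from the solver fits in $O(n\Lambda^3+\e^{-2}n\Lambda^2)$ bits. All our linear systems have polynomial condition number, so Richardson iteration solves them in polynomial time with $O(n)$ extra words. With that solver, recovery also obeys the space bound of Theorem~\ref{thm:main}.

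\appendix
\section{Supplementary material}\label{app}

The first tool is the matrix Bernstein inequality, in a form that allows bounded independence. We also apply it to scalars.

\begin{fact}[Matrix Bernstein]\label{fact:bern}
Let $Z_i$ be finitely many $2\Lambda$-wise independent symmetric random matrices of dimension at most $n$, with $\|Z_i\|\le B$.
\begin{enumerate}
\item If $\E Z_i=0$ and $\|\sum_i\E Z_i^2\|\le v$, then w.h.p. $\|\sum_iZ_i\|=O(\sqrt{v\Lambda}+B\Lambda)$.
\item If $Z_i\succeq0$, then w.h.p. $\|\sum_iZ_i\|=O(\|\sum_i\E Z_i\|+B\Lambda)$.
\end{enumerate}
\end{fact}
\begin{proof}
Let $Z=\sum_iZ_i$. For part 1 with full independence, \cite[Theorem~1.4]{Tro12} gives $\Pr[\|Z\|\ge t]\le2n\exp(-t^2/(2v+2Bt/3))$. Integrating this bound yields $(\E\tr Z^{2\Lambda})^{1/(2\Lambda)}=O(\sqrt{v\Lambda}+B\Lambda)$. This moment is the same under $2\Lambda$-wise independence, so Markov's inequality proves part 1. For part 2, apply part 1 to $Z_i-\E Z_i$ with $v=B\|\sum_i\E Z_i\|$.
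\end{proof}

\begin{fact}[Solvers and Resistance Estimates~\cite{ST14,SS11}]\label{fact:solve}
Let $M=L_H+\mu I$, where $H$ has $\wt O(n)$ edges, and $\mu$ and the edge weights lie in $[n^{-O(1)},n^{O(1)}]$.
\begin{enumerate}
\item Given $y$ with $\|y\|\le n^{O(1)}$, one can w.h.p. compute $M^{-1}y$ to entrywise error $n^{-2}$ in $\wt O(n)$ time.
\item In $\wt O(n)$ time, using $O(\Lambda)$ linear system solves, one can build a table of $O(n\Lambda)$ words that returns an estimate $\wt R_e$ for any pair $e$ in $O(\Lambda)$ time. With high probability, $R^M_e/1.1\le\wt R_e\le1.1R^M_e$ for all $e$.
\end{enumerate}
\end{fact}

Part 2 is the data structure of~\cite{SS11}, applied to $H$ together with a ground vertex that is joined to every vertex by an edge of weight $\mu$.

\begin{fact}[Unique List Recovery~\cite{LNNT16}, as stated in {\cite[Theorem~3.6]{BNS18}}]\label{fact:code}
There are constants $C>1$ and $0<\alpha<1/2$ with the following property. Let $\mathcal X$ be a finite set, let $m\le\log|\mathcal X|$, and let $\nu_1,\dots,\nu_m:\mathcal X\to[N]$ be arbitrary functions. There are an alphabet $\Sigma=[N]\times[Z]$ with $Z\le(|\mathcal X|^{1/m}N)^C$, a map $\Enc:\mathcal X\to\Sigma^m$, and a decoder $\Dec$ such that:
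\begin{enumerate}
\item The first coordinate (the name) of $\Enc(p)_t$ is $\nu_t(p)$.
\item If each of the lists $\mathcal L_1,\dots,\mathcal L_m\subseteq\Sigma$ contains one symbol of each name, then $\Dec(\mathcal L_1,\dots,\mathcal L_m)$ has at most $CN$ elements. It contains every $p$ with $\Enc(p)_t\in\mathcal L_t$ for at least $(1-\alpha)m$ values of $t$.
\item Given access to the functions $\nu_t$, the code can be constructed, and $\Enc$ and $\Dec$ evaluated, in time polynomial in $N$ and $\log|\mathcal X|$.
\end{enumerate}
\end{fact}

We take $\mathcal X$ to be the set of ports, $N=\Lambda^5$ and $m=\Theta(\Lambda/\log\Lambda)$. The alphabet size and all running times are then $\Lambda^{O(1)}$.

\end{document}
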